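\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\bbR}{{\mathbb{R}}}
\newcommand{\bbC}{{\mathbb{C}}}
\newcommand{\bbD}{{\mathbb{D}}}
\newcommand{\calB}{{\mathcal B}}
\newcommand{\calF}{{\mathcal F}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Carleson's Theorem without a Szeg\H{o} Condition]
{Carleson's Theorem for Orthogonal Polynomials without a Szeg\H{o} Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Carleson's theorem for orthogonal polynomials with respect to an arbitrary weight. If the absolutely continuous part of a measure $\mu$ on the unit circle has density $w$, then the best $L^2(d\mu)$ approximations of any $f\in L^2(d\mu)$ by trigonometric polynomials converge to $f$ almost everywhere on $\{w>0\}$. No Szeg\H o condition of any order is needed. The same holds for orthogonal polynomials on the real line, and for eigenfunction expansions on the absolutely continuous spectrum of any half-line Schr\"odinger operator or canonical system. On the singular part of the measure the theorem fails, and there the Menshov--Rademacher multiplier $\log^2n$ is optimal up to a factor $(\log\log n)^2$.
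\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction} \label{S1}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper is about pointwise convergence of expansions in orthogonal polynomials. The general facts that we use can be found in \cite{Akh,Sim}. Consider a probability measure
\[
d\mu(\theta)=w(\theta)\,\frac{d\theta}{2\pi}+d\mu_{\rm s}(\theta)
\]
with infinite support on the unit circle, where $\mu_{\rm s}$ is singular. Its orthonormal polynomials $\varphi_n$ and their reversals $\varphi_n^*(z)=z^n\overline{\varphi_n(1/\bar z)}$ obey
\begin{equation} \label{1.1}
\rho_n\varphi_{n+1}=z\varphi_n-\bar\alpha_n\varphi_n^*,\qquad
\rho_n\varphi^*_{n+1}=\varphi^*_n-\alpha_nz\varphi_n,
\end{equation}
where $\alpha_n\in\bbD$ are the Verblunsky coefficients and $\rho_n=(1-|\alpha_n|^2)^{1/2}$. Orthonormalizing $1,z,z^{-1},z^2,z^{-2},\dots$ gives the {\it CMV basis} of $L^2(d\mu)$,
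\begin{equation} \label{1.2}
\chi_{2k}=z^{-k}\varphi_{2k}^*,\qquad \chi_{2k-1}=z^{1-k}\varphi_{2k-1}.
\end{equation}
If $f=\sum c_k\chi_k$, then $\sum_{k\le 2n}c_k\chi_k$ is the trigonometric polynomial of degree at most $n$ closest to $f$ in $L^2(d\mu)$.

When $\mu$ is Lebesgue measure, {\it Carleson's theorem} \cite{Car} says that these polynomials converge to $f$ almost everywhere. For a general orthonormal system one only has the {\it Menshov--Rademacher theorem} (see \cite{KS}), which gives convergence almost everywhere if
\begin{equation} \label{1.3}
\sum_{n\ge2}|c_n|^2\log^2n<\infty.
\end{equation}
We ask for which measures the logarithm can be removed.

Asymptotic questions about $\varphi_n$ are usually studied under the Szeg\H o condition $\log w\in L^1$, which is equivalent to $\alpha\in\ell^2$, or under a {\it higher order Szeg\H o condition} $|Q|^2\log w\in L^1$ with $Q\not\equiv0$ a polynomial. Golinskii and Zlato\v s \cite{GZ} proved that for $\alpha\in\ell^4$ the latter is equivalent to $\bar Q(S)\alpha\in\ell^2$, where $S$ is the shift; see \cite{Luk,Yan} for the difficulties beyond $\ell^4$. All these conditions are quantitative ways of saying that $w>0$. Our main result is that for Carleson's theorem positivity alone is enough.

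\begin{theorem} \label{T.1.1}
Let $\mu$ be any probability measure on $\partial\bbD$ with infinite support, and let $c\in\ell^2$. Then the series
\begin{equation} \label{1.4}
\sum_{n=0}^\infty c_n\chi_n(e^{i\theta})\qquad\text{and}\qquad
\sum_{n=0}^\infty c_n\,e^{-in\theta/2}\varphi_n(e^{i\theta})
\end{equation}
converge for Lebesgue almost every $\theta$ with $w(\theta)>0$.
\end{theorem}

\begin{theorem} \label{T.1.2}
Let $d\mu=w\,dx+d\mu_{\rm s}$ be any probability measure on $\bbR$ with infinite support and finite moments, let $p_n$ be its orthonormal polynomials, and let $c\in\ell^2$. Then $\sum c_np_n(x)$ converges for Lebesgue almost every $x$ with $w(x)>0$.
\end{theorem}

{\it Remarks.} 1. In particular, for every integrable weight $w$ on a bounded interval and every $f\in L^2(w\,dx)$, the orthogonal polynomial expansion of $f$ converges to $f$ almost everywhere on $\{w>0\}$.
\smallskip

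2. If $\alpha\in\ell^4$ and $\bar Q(S)\alpha\in\ell^2$, then by \cite{GZ} the series \eqref{1.4} converge for almost every $\theta$. Any other higher order Szeg\H o theorem can be used in the same way.
\smallskip

3. The factor $e^{-in\theta/2}$ cannot be dropped. Denisov \cite{Den} recently found a continuous positive weight and $c\in\ell^2$ for which $\sum c_n\varphi_n$ diverges everywhere.
\smallskip

4. One cannot replace $L^2$ in Remark 1 by $L^p$ with any $p<2$. Jacobi weights already give counterexamples \cite{Mea}.
\smallskip

Theorem \ref{T.1.2} is classical for the Hermite and Laguerre weights \cite{Muc} and for generalized Jacobi weights \cite{Bad}. In these cases precise information about $p_n$ reduces the problem to trigonometric series. Under a Szeg\H o condition, the estimates of M\'at\'e, Nevai, and Totik \cite{MNT} for Christoffel functions lead to Ces\`aro summability. Pointwise control of the polynomials themselves in the Szeg\H o class is the subject of the nonlinear Carleson problem; see \cite{CK,MTT,Pol} and the survey in \cite{BN}. For general weights there is no such control, since Avila \cite{Avi} showed that $p_n(x)$ can be unbounded in $n$ on a subset of $\{w>0\}$ of positive measure. Our proof uses no asymptotics or pointwise bounds for the polynomials.

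Both theorems are special cases of a result on {\it canonical systems} (see \cite{Rem2})
\begin{equation} \label{1.5}
Ju'(t)=-zH(t)u(t),\qquad t\ge0,\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
Here $H(t)\ge0$ is a real symmetric $2\times2$ matrix, $H$ is locally integrable, and $\int_0^\infty\tr H=\infty$. Let $T(t,z)$ be the matrix solution with $T(0,z)={\bf 1}$, and put $\|g\|_H^2=\int_0^\infty g^*Hg\,dt$. For $z$ in the upper half-plane $\bbC_+$ there is a non-zero solution $\psi^+$ with $\|\psi^+\|_H<\infty$, unique up to a factor. The {\it Weyl function} is $m(z)=\psi_1^+(0,z)/\psi_2^+(0,z)$, and
\[
\Sigma_{\rm ac}=\{x\in\bbR : m(x+i0)\text{ exists and lies in }\bbC_+\}
\]
is the essential support of the absolutely continuous spectrum. The partial sums of the eigenfunction transform of $g$ are
\[
(S_tg)(x)=\int_0^tT(s,x)^\top H(s)g(s)\,ds .
\]

\begin{theorem} \label{T.1.3}
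For any canonical system and any $g$ with $\|g\|_H<\infty$, the limit of $(S_tg)(x)$ as $t\to\infty$ exists for almost every $x\in\Sigma_{\rm ac}$.
\end{theorem}

\begin{corollary} \label{C.1.4}
Let $V\in L^1_{\rm loc}[0,\infty)$ be real and in the limit point case at infinity, and let $f\in L^2(0,\infty)$. For almost every $x$ in the essential support of the absolutely continuous spectrum of $-d^2/dt^2+V$, the limit of $\int_0^tf\phi\,ds$ as $t\to\infty$ exists for every solution of $-\phi''+V\phi=x\phi$.
\end{corollary}

These results follow from a weak type maximal inequality with an absolute constant, Theorem \ref{T.2.1}. Our last theorem shows that the restriction to the absolutely continuous part is necessary. Without it, orthogonal polynomials behave almost as badly as the worst orthonormal systems.

\begin{theorem} \label{T.1.5}
Let $W(n)\ge1$ be non-decreasing with $W(n)=o\big((\log n/\log\log n)^2\big)$. There are a compactly supported singular continuous probability measure $\mu$ on $\bbR$ and numbers $c_n$ with $\sum c_n^2W(n)<\infty$ such that the partial sums of $\sum c_np_n(x)$ are unbounded for $\mu$-almost every $x$.
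\end{theorem}

{\it Remark.} We do not close the gap of $(\log\log n)^2$ between this result and \eqref{1.3}.
\smallskip

The proof of the maximal inequality does not use Carleson's theorem, but it follows the plan of his argument \cite{Car}. At each size $\eps$ one selects a small family of frequencies that accounts for all local coefficients of that size, and one controls each selected frequency by the exponential integrability of conjugate functions. For us the frequencies are the points $t$ in \eqref{1.5}, and the selection is a matching pursuit \cite{MZ} run along a Brownian path in $\bbC_+$. The substitute for bounded eigenfunctions is that near a typical point of $\Sigma_{\rm ac}$ the left and right Weyl functions almost match, uniformly in $t$. This principle goes back to Breimesser and Pearson \cite{BP} and Remling \cite{Rem1}. It will imply that at the selected frequencies the eigenfunctions grow by at most a small power of $1/\eps$, a loss that we can afford.

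In Section \ref{S2} we state the maximal inequality and derive the convergence results from it. Sections \ref{S3} and \ref{S4} contain the tools for its proof, which is given in Section \ref{S5}. Theorem \ref{T.1.5} is proved in Section \ref{S6}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{A Maximal Inequality and Its Consequences} \label{S2}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

The letters $C,c$ without subscripts will denote positive absolute constants. We write $|A|$ for the Lebesgue measure of $A\subset\bbR$, and $P_z$ for the harmonic measure of $\bbC_+$ at $z$.

Given $m_0\in\bbC_+$, a bounded interval $I$, and $\eta\in(0,1)$, put
\[
R(x)=\left|\frac{m(x+i0)-m_0}{m(x+i0)-\bar m_0}\right|\le1,\qquad
E=\Big\{x\in I:\int R\,dP_{x+iy}\le\eta\text{ for all }0<y\le|I|\Big\}.
\]

\begin{theorem} \label{T.2.1}
There are absolute constants $\eta$ and $C$ such that for all $H$, $m_0$, $I$, all real $g$, and all $\lambda>0$,
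\begin{equation} \label{2.1}
\Big|\Big\{x\in E:\ \sup_{t\ge0}\big|(\bar m_0,1)\,(S_tg)(x)\big|>\lambda\sqrt{\Imag m_0}\Big\}\Big|
\le C\lambda^{-2}\|g\|_H^2 .
\end{equation}
\end{theorem}

{\it Remark.} If $H={\bf 1}$ and $m_0=i$, then $E=I$ and the expression under the supremum is $|\int_0^te^{-ixs}(g_2-ig_1)\,ds|$. So \eqref{2.1} contains the weak type $(2,2)$ bound for Carleson's operator.

\begin{proof}[Proof of Theorem \ref{T.1.3}]
We may assume that $g$ is real. By Fatou's theorem, $\int R\,dP_{x+iy}\to R(x)$ almost everywhere as $y\to0$. Hence the countably many sets $E$ with rational $m_0$ and $I$ cover almost all of $\Sigma_{\rm ac}$. Fix one of them and note that $v\mapsto|(\bar m_0,1)v|$ is a norm on $\bbR^2$. By \eqref{2.1} for $g1_{[b,\infty)}$, the functions $\sup_{t,t'\ge b}|S_tg-S_{t'}g|$ tend to zero in measure on $E$ as $b\to\infty$. They decrease in $b$, so they tend to zero almost everywhere on $E$.
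\end{proof}

The next two proofs use the standard reductions to canonical systems.

\begin{proof}[Proof of Theorem \ref{T.1.1}]
Identify $v\in\bbR^2$ with $v_1+iv_2$, so that $J$ is multiplication by $i$. Let $B_n\in SL(2,\bbR)$ be the map $v\mapsto(v-\bar\alpha_n\bar v)/\rho_n$, let $V_n=B_{n-1}\cdots B_0$, and put $H=\frac12V_n^\top V_n$ on $[n,n+1)$. If $u$ solves \eqref{1.5}, then $v=V_nu$ solves $v'=\frac z2Jv$ on $[n,n+1)$ and is multiplied by $B_n$ at $t=n+1$. Therefore $e^{inz/2}(v_1+iv_2,v_1-iv_2)(n)$ solves \eqref{1.1} at the point $e^{iz}$.

Let $F$ be the Carath\'eodory function of $\mu$. For $\zeta\in\bbD$, the solution of \eqref{1.1} at $\zeta$ with initial vector $(F(\zeta)+1,F(\zeta)-1)$ is $O(|\zeta|^n)$; see \cite[Section 3.2]{Sim}. Thus $m(z)=iF(e^{iz})$, and $\Sigma_{\rm ac}\cap(0,2\pi)=\{w>0\}$ up to a null set.

For $z=\theta\in(0,2\pi)$ and $u(0)=(1,0)^\top$ we have $v_1+iv_2=e^{i\theta(t-2n)/2}\varphi_n(e^{i\theta})$ on $[n,n+1)$. Take $g=c_nV_n^{-1}(1,i)^\top$ on this interval. Then $\|g\|_H^2=\sum|c_n|^2$, and the first component of $(S_Ng)(\theta)$ is
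\[
\frac{e^{i\theta/2}-1}{i\theta}\sum_{n<N}c_ne^{-in\theta/2}\varphi_n(e^{i\theta}).
\]
So Theorem \ref{T.1.3} applies to the second series in \eqref{1.4}. By \eqref{1.2}, $\chi_n$ is the complex conjugate of $e^{-in\theta/2}\varphi_n$ for even $n$, and is $e^{i\theta/2}$ times $e^{-in\theta/2}\varphi_n$ for odd $n$. Hence the even and the odd part of the first series converge too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.2} and Corollary \ref{C.1.4}]
Let $q_n$ be the polynomials of the second kind and $e_n=(p_n(0),q_n(0))^\top$. If $\sum|e_n|^2<\infty$, then the moment problem is indeterminate and $\sum p_n(x)^2<\infty$ for all $x$ (see \cite{Akh}), so the claim is trivial. Otherwise put $H=e_ne_n^\top$ on $[n,n+1)$. By variation of parameters, both $p_n$ and $q_n$ satisfy
\[
y_n(z)=y_n(0)+z\sum_{k<n}(e_n^\top Je_k)\,y_k(z).
\]
Hence $e_n^\top T(t,z)=(p_n(z),q_n(z))$ on $[n,n+1)$. The numbers $q_n(z)+p_n(z)\int(x-z)^{-1}d\mu$ are the coefficients of $(x-z)^{-1}$, so they are square summable. Thus $m(z)=\int(x-z)^{-1}d\mu$, and $\Sigma_{\rm ac}=\{w>0\}$ up to a null set. Now use Theorem \ref{T.1.3} with $g=c_ne_n/|e_n|^2$ on $[n,n+1)$.

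For the corollary, let $p(t,z)$ and $q(t,z)$ be the solutions at energy $z$ with $p(0)=q'(0)=1$ and $p'(0)=q(0)=0$. Put $e(t)=(q(t,0),p(t,0))^\top$ and $H=ee^\top$. In the same way $e^\top T=(q,p)$, so $m$ is the usual Weyl function, and we take $g=fe/|e|^2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Weyl Functions and Local Norms} \label{S3}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now fix $H$, $m_0$, and $I$ with $E\neq\emptyset$. By monotone convergence it suffices to prove \eqref{2.1} for $g$ supported in a bounded interval $[0,b]$. The points of $[0,b]$ will be called {\it sites}.

Let $d$ be the hyperbolic distance given by $|dz|/(2|\Imag z|)$ on either half-plane, and let $B(z,r)$ be the closed hyperbolic disc in $\bbC_+$. For an interval $\Delta$ with center $x_\Delta$, put $z_\Delta=x_\Delta+i|\Delta|$. A non-negative harmonic function $h$ on $\bbC_+$ satisfies Harnack's inequality $h(z)\le e^{2d(z,z')}h(z')$ and the weak type bound
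\begin{equation} \label{3.1}
\Big|\Big\{x\in\Delta:\sup_{0<y\le|\Delta|}h(x+iy)>\lambda\Big\}\Big|\le C\lambda^{-1}|\Delta|\,h(z_\Delta).
\end{equation}

For $u\in\bbC^2$ write $[u]=\Imag(u_1\bar u_2)$. If $Ju'=-H(zu+g)$ with $g$ real, then
\begin{equation} \label{3.2}
[u]'=-(\Imag z)\,u^*Hu+(\Imag u)^\top Hg .
\end{equation}
Put $\psi^-(t,z)=T(t,z)(\bar m_0,1)^\top$ and $m_\pm(t,z)=\psi_1^\pm(t,z)/\psi_2^\pm(t,z)$. By \eqref{3.2}, $m_-(t,\cdot)$ maps $\bbC_+$ into the lower half-plane. The function $m_+(t,\cdot)$ is the Weyl function of the system on $[t,\infty)$. It maps $\bbC_+$ into itself, since otherwise it would be a constant in $\bbR\cup\{\infty\}$ and we would have $R=1$ almost everywhere. As $T(t,x)\in SL(2,\bbR)$ for real $x$, the boundary values satisfy
\begin{equation} \label{3.3}
\left|\frac{m_+(t,x)-\overline{m_-(t,x)}}{m_+(t,x)-m_-(t,x)}\right|=R(x)\qquad\text{for every }t.
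\end{equation}

A constant matrix $A\in SL(2,\bbR)$ gives a change of coordinates $u\mapsto Au$, $g\mapsto Ag$, $H\mapsto A^{-\top}HA^{-1}$. It preserves the equation and $[u]$, and it acts on $m_\pm$ as a M\"obius map. We call the new coordinates {\it adapted to $(t,z)$} if they make $m_-(t,z)=-i$. This determines $A$ up to a rotation, so we can define
\[
|u|_{t,z}=|Au|,\qquad |v|^*_{t,z}=|A^{-\top}v|,\qquad \tau(t,z)=\tr\big(A^{-\top}H(t)A^{-1}\big).
\]
These two norms are dual to each other, and
\begin{equation} \label{3.4}
|JH(t)u|_{t,z}\le\tau|u|_{t,z},\qquad |H(t)g|^*_{t,z}\le(\tau\,g^\top Hg)^{1/2}.
\end{equation}
If $A$ and $A'$ send the points $\zeta$ and $\zeta'$ to $-i$, then $\|A'A^{-1}\|=e^{d(\zeta,\zeta')}$. So when $m_-$ moves by a distance $d$, the norms change by a factor at most $e^d$, and $\tau$ (for fixed $t$) by at most $e^{2d}$. We measure the distance between two sites, as seen from $z$, by
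\[
\ell_z(s,t)=(\Imag z)\,\Big|\int_s^t\tau(k,z)\,dk\Big| .
\]
Finally, let $\gamma=1/100$ and
\[
\Omega=\bigcup\big\{B(x+iy,3): x\in E,\ 0<y\le|I|\big\}.
\]
All statements below hold when $\eta$ is a sufficiently small absolute constant.

\begin{lemma} \label{L.3.1}
For $z\in\Omega$ and every site $t$,
\begin{equation} \label{3.5}
d\big(m_+(t,z),\overline{m_-(t,z)}\big)\le C\eta .
\end{equation}
If $x\in E$, $0<y'\le y\le|I|$, $z\in B(x+iy,3)$, and $z'\in B(x+iy',3)$, then the norms $|\cdot|_{t,z}$ and $|\cdot|_{t,z'}$ differ by a factor at most $2(y/y')^\gamma$, and
\begin{equation} \label{3.6}
\ell_{z'}(s,t)\le C(y'/y)^{1/2}\,\ell_z(s,t).
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\Omega$ and use coordinates adapted to $(t,z)$. The function $f=(m_+-i)/(m_++i)$ is analytic and $h=(\bar m_--i)/(\bar m_-+i)$ is anti-analytic. Both are bounded by $1$, and $h(z)=0$. By \eqref{3.3}, $|f-h|=R\,|1-\bar hf|\le2R$ almost everywhere on $\bbR$. The Poisson representation of $f-h$ and Harnack's inequality give
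\[
|f(z)|+(\Imag z)\,|\bar\partial h(z)|\le C\int R\,dP_z\le C\eta .
\]
This proves \eqref{3.5} and shows that the hyperbolic derivative of $m_-(t,\cdot)$ is at most $C\eta$ on $\Omega$. For $z,z'$ as in the statement we get $d(m_-(t,z),m_-(t,z'))\le C\eta(1+\log(y/y'))$. This implies the remaining claims.
\end{proof}

Write $\Phi(t,s;x)=T(t,x)T(s,x)^{-1}$.

\begin{lemma} \label{L.3.2}
Let $z=x+iy\in\bbC_+$. Then
\begin{align}
|\psi^-(t,z)|_{t,z}&=e^{\ell_z(s,t)/2}\,|\psi^-(s,z)|_{s,z} &&(s\le t), \label{3.7}\\
|\Phi(t,s;x)u|_{t,z}&\le e^{\ell_z(s,t)/2}\,|u|_{s,z} &&(\text{all }s,t\text{ and }u\in\bbC^2). \label{3.8}
\end{align}
\end{lemma}

\begin{proof}
Let $\psi=\psi^-$ and $N=-[\psi]$. In adapted coordinates $\psi(t)$ is a multiple of $(-i,1)^\top$, so $|\psi|_{t,z}^2=2N$ and $\psi^*H\psi=\tau N$. Thus \eqref{3.2} reads $N'=y\tau N$, which gives \eqref{3.7}.

The vector $\tilde\psi=T(t,x)^{-1}\psi$ satisfies $\tilde\psi'=iy\,T(t,x)^{-1}JH\psi$. Hence the point $\tilde\psi_1/\tilde\psi_2$, which is the image of $m_-(t,z)$ under $T(t,x)^{-1}$, moves with hyperbolic speed
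\[
\frac{|\det(\tilde\psi',\tilde\psi)|}{2N}=\frac{y\,|\psi^\top H\psi|}{2N}\le\frac{y\tau}2 .
\]
So $\Phi(t,s;x)$ maps $m_-(s,z)$ to within $\ell_z(s,t)/2$ of $m_-(t,z)$, and \eqref{3.8} follows.
\end{proof}

A {\it source} is an $\bbR^2$-valued measure on $[0,b]$ of the form $\sigma=Hg\,dt+\sum_jv_j\delta_{t_j}$, where $\|g\|_H<\infty$ and the sum is finite. We write $\sigma_g=Hg\,dt$. Define
\[
G(t,s;z)=\frac{\psi^+(t,z)\,\psi^-(s,z)^\top}{\psi_1^-\psi_2^+-\psi_1^+\psi_2^-}\quad(t>s),\qquad
G(t,s;z)=G(s,t;z)^\top\quad(t<s),
\]
where the denominator does not depend on the site. The jump of $G$ across the diagonal is the real matrix $J$, so $\Imag G$ is continuous. The function $u_\sigma(t,z)=\int G(t,s;z)\,d\sigma(s)$ is analytic in $z$ and solves $J\,du=-zHu\,dt-d\sigma$. It is a multiple of $\psi^-$ at $0-$ and of $\psi^+$ at $b+$. We define a symmetric bilinear form on sources by
\[
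\langle\sigma,\sigma'\rangle_z=\int\big(\Imag u_\sigma(t,z)\big)^\top d\sigma'(t),\qquad
\|\sigma\|_z^2=\langle\sigma,\sigma\rangle_z .
\]

\begin{lemma} \label{L.3.3}
{\rm (a)} For each source, $\|\sigma\|_z^2$ is a non-negative harmonic function of $z\in\bbC_+$. Also, $\|\sigma_g\|_z^2\le\|g\|_H^2/\Imag z$.

{\rm (b)} If $z\in\Omega$, then $\frac12|v|^*_{t,z}\le\|v\delta_t\|_z\le|v|^*_{t,z}$ and
\begin{equation} \label{3.9}
|\langle v\delta_s,v'\delta_t\rangle_z|\le Ce^{-\ell_z(s,t)/2}\,\|v\delta_s\|_z\|v'\delta_t\|_z .
\end{equation}

{\rm (c)} If $z\in\Omega$ and $\Lambda$ is a set of sites with mutual $\ell_z$-distances at least $1$, then
\begin{equation} \label{3.10}
\sum_{t\in\Lambda}|u_{\sigma_g}(t,z)|_{t,z}^2\le C\|g\|_H^2/\Imag z .
\end{equation}
\end{lemma}

\begin{proof}
(a) Harmonicity is clear. Let $u=u_\sigma$ and $y=\Imag z$. At $t_j$ the function $u$ jumps by $Jv_j$, so $[u]$ jumps by $v_j^\top\Imag u$. Integrating \eqref{3.2} gives
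\[
\|\sigma\|_z^2=y\int_0^bu^*Hu\,dt+[u(b+)]-[u(0-)]\ge y\int_0^bu^*Hu\,dt .
\]
For $\sigma=\sigma_g$, the Cauchy--Schwarz inequality now gives $\|\sigma\|_z^2\le y^{-1/2}\|\sigma\|_z\|g\|_H$.

(b) In coordinates adapted to $(t,z)$ we have $m_-=-i$ and $m_+=i+O(\eta)$. Hence $\Imag G(t,t;z)=\frac12{\bf 1}+O(\eta)$, which is the first claim. Also, the denominator of $G$ has modulus at least $c\,|\psi^+(t)|_{t,z}|\psi^-(t)|_{t,z}$. By \eqref{3.7},
\begin{equation} \label{3.11}
|G(t,s;z)v|_{t,z}\le Ce^{-\ell_z(s,t)/2}\,|v|^*_{s,z}
\end{equation}
for $s<t$, and by duality also for $s>t$. This gives \eqref{3.9}.

(c) By \eqref{3.11}, \eqref{3.4}, and the Cauchy--Schwarz inequality,
\[
|u_{\sigma_g}(t,z)|^2_{t,z}\le C\int_0^b e^{-\ell_z(s,t)/2}\tau\,ds\int_0^b e^{-\ell_z(s,t)/2}g^\top Hg\,ds .
\]
The first integral is at most $4/y$, and $\sum_{t\in\Lambda}e^{-\ell_z(s,t)/2}\le C$ for each $s$.
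\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An Estimate for Conjugate Functions} \label{S4}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section gives a local form of the exponential integrability of conjugate functions, by a stopping time argument of John--Nirenberg type. For a function $a(y)$ on an interval, let $V(a)$ be the supremum of $(\sum_j|a(y_{j+1})-a(y_j)|^3)^{1/3}$ over all finite increasing sequences $y_j$. We will use the variational inequality for the Poisson semigroup \cite{JSW,LX}:
\begin{equation} \label{4.1}
\int_\bbR V\Big(y\mapsto\int\phi\,dP_{x+iy}\Big)^2dx\le C\int_\bbR|\phi|^2dx,\qquad\phi\in L^2(\bbR).
\end{equation}

Let $f$ be analytic in $\bbC_+$, let $\Delta_0$ be an interval, and let $0<\kappa\le1\le K$. Call $z$ {\it quiet} if $|\Imag f|\le\kappa$ on $B(z,2)$. A {\it long run} over $x\in\Delta_0$ is an interval $[y',y'']\subset(0,|\Delta_0|]$ such that $x+iy$ is quiet for all $y\in[y',y'']$ and
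\[
|f(x+iy')-f(x+iy'')|\ge K\kappa .
\]

\begin{lemma} \label{L.4.1}
{\rm (a)} The set of $x\in\Delta_0$ that have a long run with $y''=|\Delta_0|$ has measure at most $Ce^{-cK}|\Delta_0|$.

{\rm (b)} Suppose that $\Imag f$ is the difference of two non-negative harmonic functions, each at most $1$ at $z_{\Delta_0}$. Then the set of $x\in\Delta_0$ that have any long run has measure at most $C\kappa^{-3}e^{-cK}|\Delta_0|$.
\end{lemma}

\begin{proof}
We may assume that $K$ is large. For a dyadic subinterval $\Delta$ of $\Delta_0$, the box $W_\Delta=\bar\Delta\times[|\Delta|/2,|\Delta|]$ has hyperbolic diameter less than $1$. Call $\Delta$ quiet if $W_\Delta$ contains a quiet point. In that case $|\Imag f|\le\kappa$ on $W_\Delta$, and $f$ oscillates by at most $C_1\kappa$ there, with $C_1$ absolute.

Let $A\ge2C_1+2$ be a large absolute constant. For quiet $\Delta$, let $\calG_1(\Delta)$ consist of the maximal dyadic $\Delta'\subset\Delta$ such that all dyadic $\Delta''$ with $\Delta'\subset\Delta''\subset\Delta$ are quiet and $|f(z_{\Delta'})-f(z_\Delta)|\ge A\kappa$. By maximality this difference is at most $(A+C_1)\kappa$. We claim that
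\begin{equation} \label{4.2}
\sum_{\Delta'\in\calG_1(\Delta)}|\Delta'|\le\tfrac12|\Delta| .
\end{equation}

Take finitely many of the $\Delta'$, and let $D$ be the union of the boxes of all the corresponding $\Delta''$. Then $D$ is the region between height $|\Delta|$ and the graph of a step function $\beta$ on $\Delta$. Each step of $\beta$ is as high as it is wide, so $\partial D$ has length at most $6|\Delta|$. Subtract the real constant $\Real f(z_\Delta)$ from $f$. On $D$ we then have $|f|\le2A\kappa$, and so
\[
|\Imag f^2|\le4A\kappa^2,\qquad \Real f^2\ge|f|^2-2\kappa^2 .
\]
On the top side of $D$ we have $|f|\le C\kappa$. The real part of the identity $\int_{\partial D}f^2dz=0$ therefore gives
\[
\int_\Delta|f(x+i\beta(x))|^2dx\le CA\kappa^2|\Delta| .
\]
The integrand is at least $A^2\kappa^2/4$ on each chosen $\Delta'$. This proves \eqref{4.2} for large $A$.

Let $\calG_{k+1}(\Delta)$ be the union of the $\calG_1(\Delta')$ over $\Delta'\in\calG_k(\Delta)$. The intervals of $\calG_k(\Delta)$ have total length at most $2^{-k}|\Delta|$. Call a quiet interval a {\it root} if it is $\Delta_0$ or if its parent is not quiet. Let $k\ge cK$ be the largest integer with $2(k+1)(A+C_1)<K$.

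Suppose that $x$ is not a dyadic endpoint and has a long run. The boxes meeting the run belong to a chain of quiet intervals, which we continue upward to a root $\Delta$. If $x$ were in no interval of $\calG_{k+1}(\Delta)$, then $|f-f(z_\Delta)|\le(k+1)(A+C_1)\kappa$ on all these boxes, and the run would not be long. So $x$ lies in an interval of $\calG_{k+1}(\Delta)$. In case (a) the root is $\Delta_0$, and we are done.

For (b), let $V_f(x)$ be the variation $V$ of $f(x+iy)$ over $0<y\le|\Delta_0|$. We first show that
\begin{equation} \label{4.3}
|\{x\in\Delta_0:V_f(x)>M\}|\le CM^{-1/6}|\Delta_0|,\qquad M\ge1.
\end{equation}
Up to a constant, $f=f_1-f_2$ with $\Imag f_j\ge0$ and $|f_j(z_{\Delta_0})|\le1$. The functions $\phi_j=(f_j+i)^{-1}$ are bounded by $1$. Apply \eqref{4.1} to their boundary values on $3\Delta_0$. The Poisson integral of the rest has $y$-derivative at most $C/|\Delta_0|$ over $\Delta_0$. Thus $\int_{\Delta_0}V_{\phi_j}dx\le C|\Delta_0|$. Next, $(f_j+i)^{1/2}$ takes values in the first quadrant, so its modulus is at most the sum of its real and imaginary parts, and \eqref{3.1} applies. Outside a set of measure $CM^{-1/6}|\Delta_0|$ we therefore have $\sup_y|f_j+i|\le M^{1/3}$ and $V_{\phi_j}\le M^{1/3}/2$. Since $V_{f_j}\le\sup_y|f_j+i|^2\,V_{\phi_j}$, we get \eqref{4.3}.

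Let $\calF$ be the union of the $\calG_1(\Delta)$ over all roots $\Delta$. Each $\Delta'\in\calF$ containing $x$ produces a change of at least $\kappa$ in $f(x+iy)$ between $y=|\Delta'|$ and $y=|\Delta|$. These ranges of $y$ are disjoint. So if $V_f(x)\le M$, then $x$ lies in at most $(M/\kappa)^3$ members of $\calF$. The members of $\calF$ that are contained in at most $(M/\kappa)^3$ members have total length at most $(M/\kappa)^3|\Delta_0|$. If $x$ has a long run and $V_f(x)\le M$, then $x$ lies in an interval of $\calG_k(\Delta')$ for one such member $\Delta'$. Hence the set in (b) has measure at most
\[
\big(CM^{-1/6}+(M/\kappa)^32^{-k}\big)|\Delta_0| ,
\]
and we take $M=2^{k/4}$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the Maximal Inequality} \label{S5}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a real $g$ supported in $[0,b]$, and put $u=u_{\sigma_g}$ and
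\[
a_t(z)=|\Imag u(t,z)|_{t,z},\qquad a_t^*(z)=\max_{B(z,2)}a_t .
\]
For $H={\bf 1}$, the vector $\Imag u(t,z)$ is a local Fourier coefficient of $\hat g$ at frequency $t$, and $\Real u$ is its conjugate function. Our goal is to bound $|u(t,x+iy)|_{t,x+iy}$ uniformly in $t$ and $y$, for most $x\in E$.

Let $\eps_0>0$ be a small absolute constant, chosen after $\eta$. The letter $\eps$ will denote one of the numbers $2^{-j}\eps_0$, $j\ge0$. Let $E'$ be the set of $x\in E$ such that $\|\sigma_g\|_z\le\eps_0$ on $B(x+iy,3)$ for all $0<y\le|I|$. By Lemma \ref{L.3.3}(a), Harnack's inequality, and \eqref{3.1},
\begin{equation} \label{5.1}
|E\setminus E'|\le C\eps_0^{-2}\|g\|_H^2 .
\end{equation}
By Lemma \ref{L.3.3}(b), $a_t\le\eps_0$ on these discs for every $t$. We also record the interior estimate for analytic functions. In view of Lemma \ref{L.3.1}, for $z=x+iy$ with $x\in E$ and $y\le|I|$ it reads
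\begin{equation} \label{5.2}
\max_{\zeta\in B(z,r)}(\Imag\zeta)\,|\partial_\zeta u(t,\zeta)|_{t,z}\le C\max_{B(z,r+1)}a_t,\qquad r=1,2 .
\end{equation}

\begin{definition} \label{D.5.1}
Given $\eps$, a site $s$, and $h>0$, let $h'=\min(h,|I|)$. The {\it bad set} $\calB_\eps(s,h)$ consists of those $x\in E'$ for which at least one of the following fails.
\smallskip

(i) The norms $|\cdot|_{s,x+iy}$, $0<y\le h'$, differ from each other by factors at most $\eps^{-2\gamma}$.
\smallskip

(ii) Whenever $0<y'<y''\le h'$ and $a_s^*(x+iy)\le\eps^{1-\gamma}$ for $y\in[y',y'']$, we have
\[
|u(s,x+iy')-u(s,x+iy'')|_{s,x+iy}\le\eps^{3/4}\qquad\text{for all }0<y\le h' .
\]
\end{definition}

Note that $\calB_\eps(s,h)$ increases with $h$. We first show that a single site is rarely bad.

\begin{lemma} \label{L.5.2}
For every interval $\Delta$ we have $|\calB_\eps(s,|\Delta|)\cap\Delta|\le\eps^4|\Delta|$. Consequently, $P_z(\calB_\eps(s,\Imag z))\le C\eps^4$ for all $z\in\bbC_+$.
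\end{lemma}

\begin{proof}
The second claim follows from the first by cutting $\bbR$ into intervals of length $\Imag z$. If $|\Delta|>|I|$, the first claim follows from the one for $I$. So assume that $|\Delta|\le|I|$ and that $\Delta$ meets $E'$. Use coordinates adapted to $(s,z_\Delta)$, and let
\[
\Gamma(z)=\tr G(s+,s;z)=\frac{1+m_+m_-}{m_--m_+} .
\]
This function maps $\bbC_+$ into itself by Lemma \ref{L.3.3}. By \eqref{3.5}, on $\Omega$ we have
\[
\frac{\Gamma}{i}=\frac{1+|m_-|^2}{2|\Imag m_-|}\,(1+O(\eta))=\cosh\big(2d(m_-,-i)\big)\,(1+O(\eta)).
\]
Apply Lemma \ref{L.4.1}(a) to $f=\log(\Gamma/i)$, with $\kappa=C\eta$ and $K=\gamma\kappa^{-1}\log(1/\eps)$. For $x\in E\cap\Delta$, all points $x+iy$ with $y\le|\Delta|$ are quiet, and $|f(x+i|\Delta|)|\le C$. We now fix $\eta$ so small that $e^{-cK}\le\eps^5$. Then for $x\in E\cap\Delta$ outside a set of measure $C\eps^5|\Delta|$,
\[
\cosh\big(2d(m_-(s,x+iy),-i)\big)\le C\eps^{-\gamma},\qquad 0<y\le|\Delta| .
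\]
So each $|\cdot|_{s,x+iy}$ is within a factor $\eps^{-\gamma}$ of the Euclidean norm, and (i) holds.

For such $x$ and for $[y',y'']$ as in (ii), the points $x+iy$ with $y\in[y',y'']$ are quiet for both components $u_j(s,\cdot)$, with $\kappa=2\eps^{1-2\gamma}$. If $e_1,e_2$ is the standard basis, then
\[
\Imag u_j(s,z)=\tfrac14\|\sigma_g+e_j\delta_s\|_z^2-\tfrac14\|\sigma_g-e_j\delta_s\|_z^2 ,
\]
and both terms are at most $1$ at $z_\Delta$. Apply Lemma \ref{L.4.1}(b) with $K=\eps^{-\gamma}$. Outside a further set of measure $\eps^5|\Delta|$, the difference in (ii) has Euclidean norm at most $4\eps^{1-3\gamma}$. As $4\eps^{1-4\gamma}\le\eps^{3/4}$, (ii) holds as well.
\end{proof}

We say that a site $t$ is {\it $\eps$-active} at $x+iy$ if $a_t^*(x+iy)\ge\eps$, or if $y=|I|$ and $|u(t,z_I)|_{t,z_I}\ge\eps$. The next lemma is the main step. It shows that, for most $x$, every active site is close to a site that is not bad.

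\begin{lemma} \label{L.5.3}
For each $\eps$ there is a set $Y_\eps$ with $|Y_\eps|\le C\eps\|g\|_H^2$ and with the following property. If $x\in E'\setminus Y_\eps$, $0<y_1\le|I|$, and $t$ is $\eps$-active at $x+iy_1$, then there is a site $s$ such that
\begin{equation} \label{5.3}
x\notin\calB_\eps(s,\eps^3y_1)\qquad\text{and}\qquad\ell_{x+iy_1}(s,t)\le C\log(1/\eps).
\end{equation}
\end{lemma}

\begin{proof}
Among the sites with $|u(t,z_I)|_{t,z_I}\ge\eps$, choose a maximal set $\Lambda$ with mutual $\ell_{z_I}$-distances at least $1$. By \eqref{3.10} and Lemma \ref{L.5.2}, the union of the $\calB_\eps(s,|I|)$ over $s\in\Lambda$ has measure at most $C\eps^2\|g\|_H^2$. We put this union into $Y_\eps$. By \eqref{3.6}, this takes care of the second way of being active.

For the first way we select sites at random. Start a planar Brownian motion at $Z_0=x_I+1000i|I|$, and let $X\in\bbR$ be its exit point from $\bbC_+$. Put $r=c_1\eps$ with $c_1$ a small absolute constant. Let $Z_j$ be the position of the motion when it first reaches the height $h_j=1000|I|e^{-jr}$.

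We keep a current source $\sigma$, which initially is $\sigma_g$. At step $j=0,1,\dots$ we look for a rational site $s$ and a rational vector $v$ with
\[
\|v\delta_s\|_{Z_j}<1\qquad\text{and}\qquad
\|\sigma-v\delta_s\|_{Z_j}^2<\|\sigma\|_{Z_j}^2-\eps^2/100 .
\]
If such pairs exist, we take the first one in a fixed enumeration, replace $\sigma$ by $\sigma-v\delta_s$, and say that $v\delta_s$ was {\it selected} at step $j$. We repeat this as long as possible, which is finitely many times, and call the result $\sigma_j$. By continuity in $s$ and $v$,
\begin{equation} \label{5.4}
|\langle\sigma_j,v\delta_t\rangle_{Z_j}|\le\frac\eps{10}\,\|v\delta_t\|_{Z_j}\qquad\text{for all }t\text{ and }v .
\end{equation}

Let $n_j$ be the number of selections up to step $j$, and let $n_\infty=\lim n_j$. By Lemma \ref{L.3.3}(a), $\|\sigma_j\|_{Z_j}^2+n_j\eps^2/100$ is a supermartingale. Hence
\begin{equation} \label{5.5}
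\mathbb E\,n_\infty\le100\eps^{-2}\|\sigma_g\|_{Z_0}^2\le\eps^{-2}\|g\|_H^2/|I| .
\end{equation}
We say that the path {\it fails} if one of the following happens:
\begin{itemize}
\item $n_\infty>\eps^{-4}$;
\item some $v\delta_s$ selected at a step $j$ has $\|v\delta_s\|_{Z_k}^2>\eps^{-4}$ for some $k\ge j$;
\item some $v\delta_s$ selected at a step $j$ has $X\in\calB_\eps(s,h_j)$.
\end{itemize}
Conditionally on $Z_0,\dots,Z_j$, a selection made at step $j$ causes the second event with probability at most $\eps^4$, by the maximal inequality for non-negative supermartingales. It causes the third with probability at most $C\eps^4$, by Lemma \ref{L.5.2}. So \eqref{5.5} gives
\[
\mathbb P(\text{failure})\le C\eps^4\,\mathbb E\,n_\infty\le C\eps^2\|g\|_H^2/|I| .
\]

Given $X=x$, the variable $\Real Z_j$, $j\ge1$, has the density
\begin{equation} \label{5.6}
\xi\mapsto\frac{\Pi_{h_0-h_j}(\xi-x_I)\,\Pi_{h_j}(x-\xi)}{\Pi_{h_0}(x-x_I)},\qquad
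\Pi_h(\xi)=\frac h{\pi(\xi^2+h^2)} .
\end{equation}
Let $x\in I$, $y_1\le|I|$, and $z'\in B(x+iy_1,2)$. One of the lines $\Imag z=h_j$ meets $B(z',r)$ in a segment of length at least $crh_j$. For this $j$ we have $h_j\le h_0/2$, and the density \eqref{5.6} is at least $c/h_j$ on the segment. Thus
\begin{equation} \label{5.7}
\mathbb P\big(Z_j\in B(z',r)\,\big|\,X=x\big)\ge c_2\eps
\end{equation}
with $c_2>0$ absolute. We add to $Y_\eps$ all $x\in I$ with $\mathbb P(\text{failure}\,|\,X=x)\ge c_2\eps$. The density of $X$ is at least $c/|I|$ on $I$, so these $x$ have measure at most $C\eps\|g\|_H^2$.

Now let $x\in E'\setminus Y_\eps$, and suppose that $a_t(z')\ge\eps$ for some $z'\in B(x+iy_1,2)$. By Lemma \ref{L.3.3}(b) there is a source $e=v\delta_t$ with $\|e\|_{z'}\le1$ and $\langle\sigma_g,e\rangle_{z'}\ge\eps$. By \eqref{5.7} there is a path with $X=x$ that does not fail and has $Z_j\in B(z',r)$ for some $j$. Since $\|\sigma_g\|_{z'}\le1$ and $c_1$ is small, Harnack's inequality and polarization give
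\[
\|e\|_{Z_j}\le2,\qquad\langle\sigma_g,e\rangle_{Z_j}\ge\eps/2 .
\]
Together with \eqref{5.4}, this shows that $\langle\sigma_g-\sigma_j,e\rangle_{Z_j}\ge\eps/4$. But $\sigma_g-\sigma_j$ is a sum of at most $\eps^{-4}$ selected sources, each of norm at most $\eps^{-2}$ at $Z_j$. By \eqref{3.9}, one of them sits at a site $s$ with $\ell_{Z_j}(s,t)\le C\log(1/\eps)$. It was selected at a height at least $h_j\ge\eps^3y_1$, and the path does not fail. With \eqref{3.6}, this gives \eqref{5.3}.
\end{proof}

We next transfer the properties (i) and (ii) from $s$ to $t$.

\begin{lemma} \label{L.5.4}
Let $x\in E'\setminus Y_\eps$ and $0<y_*\le y_2\le y_1\le|I|$. Assume that
\begin{equation} \label{5.8}
|u(k,x+iy)|_{k,x+iy}\le1\qquad\text{for all sites }k\text{ and all }y\in[y_*,|I|].
\end{equation}
Let $t$ be $\eps$-active at $x+iy_1$, and let $a_t^*(x+iy)\le2\eps$ for $y\in[y_2,y_1]$. Then the norms $|\cdot|_{t,x+iy}$, $0<y\le y_1$, differ by factors at most $C\eps^{-5\gamma}$, and
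\begin{equation} \label{5.9}
|u(t,x+iy_1)-u(t,x+iy_2)|_{t,x+iy_*}\le\eps^{1/2} .
\end{equation}
\end{lemma}

\begin{proof}
Take $s$ from Lemma \ref{L.5.3} and put $y_3=\eps^3y_1$. By \eqref{5.3} and \eqref{3.6},
\begin{equation} \label{5.10}
\ell_z(s,t)\le C\eps^{3/2}\log(1/\eps)\le\eps\qquad\text{for }z\in B(x+iy,2),\ y\le y_3 .
\end{equation}
By \eqref{3.8}, for $y\le y_3$ the matrix $\Phi(t,s;x)$ carries $|\cdot|_{s,x+iy}$ to $|\cdot|_{t,x+iy}$ up to a factor $2$. So by (i), the latter norms differ by at most $4\eps^{-2\gamma}$ for $y\le y_3$. For $y\in[y_3,y_1]$ they differ by at most $2\eps^{-3\gamma}$, by Lemma \ref{L.3.1}. This proves the first claim.

By this claim and \eqref{5.2}, the change of $u(t,x+iy)$ between $y=y_1$ and $y=\max(y_2,y_3)$ is at most $C\eps^{1-5\gamma}\log(1/\eps)$ in the norm $|\cdot|_{t,x+iy_*}$. This proves \eqref{5.9} if $y_2\ge y_3$, so assume that $y_2<y_3$.

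Let $z=x'+iy'\in B(x+iy,2)$ with $y\in[y_2,y_3]$. Since $u'=x'JHu+JHg+iy'JHu$, we have
\begin{equation} \label{5.11}
u(t,z)=\Phi(t,s;x')u(s,z)+\beta(x')+iy'\int_s^t\Phi(t,k;x')JH(k)u(k,z)\,dk ,
\end{equation}
where $\beta(x')=\int_s^t\Phi(t,k;x')JHg\,dk$ is real and independent of $y'$. By \eqref{5.8}, \eqref{5.2}, and $a_k\le\eps_0$, we have $|u(k,z)|_{k,z}\le C$ for all $k$. So \eqref{3.4}, \eqref{3.8}, and \eqref{5.10} show that the last term in \eqref{5.11} is at most $C\eps$ in the norm $|\cdot|_{t,z}$.

Taking imaginary parts in \eqref{5.11}, we obtain $a_s^*(x+iy)\le C\eps\le\eps^{1-\gamma}$ on $[y_2,y_3]$. Hence (ii) applies to this interval. Subtracting \eqref{5.11} at $z=x+iy_2$ from \eqref{5.11} at $z=x+iy_3$ now gives
\[
|u(t,x+iy_3)-u(t,x+iy_2)|_{t,x+iy_*}\le2\eps^{3/4}+C\eps^{1-2\gamma},
\]
and \eqref{5.9} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.2.1}]
By homogeneity we may take $\lambda=\sqrt2$. We may also assume that $\|g\|_H^2/|I|$ is less than a small absolute constant, since otherwise \eqref{2.1} is trivial. Then \eqref{3.10} for a single site gives $|u(t,z)|_{t,z}\le\eps_0$ for all $t$ and all $z\in I+i|I|$.

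Let $E''=E'\setminus\bigcup_\eps Y_\eps$. By \eqref{5.1} and Lemma \ref{L.5.3}, $|E\setminus E''|\le C\|g\|_H^2$. Fix $x\in E''$. We claim that
\begin{equation} \label{5.12}
\max_{0\le t\le b}|u(t,x+iy)|_{t,x+iy}<1\qquad\text{for all }0<y\le|I| .
\end{equation}
The left side is continuous in $y$. If the claim fails, let $y_*$ be the largest $y\le|I|$ for which it equals $1$, and let $t$ attain the maximum there. Then \eqref{5.8} holds.

The larger of the numbers $a_t^*(x+i|I|)$ and $|u(t,z_I)|_{t,z_I}$ is at most $\eps_0$, and it is positive because $u(t,\cdot)\not\equiv0$. So it lies in $[\eps_1,2\eps_1)$ for some $\eps_1=2^{-j}\eps_0$, and $t$ is $\eps_1$-active at $x+i|I|$. Let $y$ decrease from $|I|$ to $y_*$, and cut this range where $a_t^*(x+iy)$ first reaches $2\eps_1,4\eps_1,\dots$. Since $a_t^*\le\eps_0$, we get finitely many intervals, and Lemma \ref{L.5.4} applies to them with $\eps=\eps_1,2\eps_1,\dots$ in turn. Moreover, \eqref{5.2} and the first claim of that lemma give
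\[
|u(t,x+i|I|)|_{t,x+iy_*}\le C\eps_1^{1-5\gamma}\le\eps_1^{1/2} .
\]
Adding up, we find
\[
1=|u(t,x+iy_*)|_{t,x+iy_*}\le\eps_1^{1/2}+\sum_\eps\eps^{1/2}\le5\eps_0^{1/2} .
\]
This contradiction proves \eqref{5.12}.

Finally, the function $(\psi^-)^\top Ju$ vanishes at $t=0$ and has derivative $-(\psi^-)^\top Hg$. So for $z=x+iy$ with $y\le|I|$,
\[
\Big|\int_0^t\psi^-(s,z)^\top Hg\,ds\Big|\le|\psi^-(t,z)|_{t,z}\,|u(t,z)|_{t,z}\le\big(-2[\psi^-(t,z)]\big)^{1/2} .
\]
Letting $y\to0$ gives $|(\bar m_0,1)(S_tg)(x)|\le\sqrt{2\Imag m_0}$ for all $t$ and all $x\in E''$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Divergence on the Singular Part} \label{S6}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove Theorem \ref{T.1.5} by taking tensor products of finite examples. Let $\nu$ be a probability measure with $K$ atoms $x_i\in\bbR$ of masses $\nu_i$, and put $\omega(x)=\prod(x-x_i)$. The matrix
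\[
U(\nu)=\big(\sqrt{\nu_i}\,p_n(x_i;\nu)\big)_{0\le i,n<K}
\]
is orthogonal, and its rows are the eigenvectors of the Jacobi matrix of $\nu$. We call a matrix {\it admissible} if it is a limit of matrices $U(\nu)$, up to the order of the rows and the signs of the rows and columns. In particular, the normalized eigenvectors of a real symmetric tridiagonal matrix with non-zero off-diagonal entries are the rows of an admissible matrix. It follows that reversing the order of the columns preserves admissibility.

Part (a) of the next lemma is a limiting form of the method of polynomial mappings (cf.\ \cite{GVA}).

\begin{lemma} \label{L.6.1}
{\rm (a)} Let $\nu'$ be a probability measure with $K'$ atoms $\xi_j$ of masses $\nu'_j$, and let $\nu\star_\delta\nu'$ have mass $\nu_i\nu'_j$ at $x_{ij}=x_i+\delta\xi_j/\omega'(x_i)$. Then, as $\delta\to0$,
\[
p_{n+Kk}(x_{ij};\nu\star_\delta\nu')\to p_n(x_i;\nu)\,p_k(\xi_j;\nu'),\qquad n<K,\ k<K' .
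\]
In particular, tensor products of admissible matrices are admissible.

{\rm (b)} Let $\tilde\nu_\delta$ be the uniform measure on the $2K$ points $x_i^\pm=x_i\pm\delta\sqrt{K\nu_i}/\omega'(x_i)$. Then, as $\delta\to0$,
\[
p_{K+n}(x_i^\pm;\tilde\nu_\delta)\to\pm\sqrt K\,U(\nu)_{i,n},\qquad n<K .
\]
\end{lemma}

\begin{proof}
In (a), $\omega(x_{ij})/\delta\to\xi_j$. So the polynomials $p_n(x;\nu)\,p_k(\omega(x)/\delta;\nu')$ have the stated limits on the atoms, and their Gram matrix tends to the identity. They have degree $n+Kk$ and positive leading coefficients. Hence the Gram--Schmidt process changes their values on the atoms by $o(1)$. For (b), argue in the same way with the orthonormal polynomials of the uniform measure on $\{x_i\}$, followed by the polynomials $p_n(x;\nu)\,\omega(x)/\delta$.
\end{proof}

\begin{lemma} \label{L.6.2}
For each integer $L\ge4$ there are a uniform probability measure $\nu$ on $2L^{4L}$ points and real numbers $c_k$, $1\le k<2L^{4L}$, with $\sum c_k^2\le1$, such that
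\begin{equation} \label{6.1}
\max_n\Big|\sum_{k\le n}c_kp_k(x;\nu)\Big|\ge\frac L{200}
\end{equation}
on at least half of the atoms.
\end{lemma}

\begin{proof}
Put $K=L^2$, $a=1-1/L$, and $a'=\sqrt{1-a^2}$. In $\bbR^K$, with the standard basis $e_0,\dots,e_{K-1}$, define $s_0=e_0$ and
\[
r_i=ae_i-a's_{i-1},\qquad s_i=a'e_i+as_{i-1},\qquad 1\le i<K .
\]
Let $U$ be the orthogonal matrix with rows $r_1,\dots,r_{K-1},s_{K-1}$.

We first show that $U$ is admissible. The entries of $s_{K-1}$ are positive. Let $b_i\neq0$ be a combination of $e_{i-1}$ and $e_i$ orthogonal to $s_{K-1}$. Then $b_1,\dots,b_i$ and $r_1,\dots,r_i$ span the same space, namely the orthogonal complement of $s_i$ in the span of $e_0,\dots,e_i$. For $\delta_k>0$, the tridiagonal matrix $\sum_{k\le i}\delta_kb_kb_k^\top$ has this space as its range, and its non-zero eigenvalues are simple. When we add $\delta_{i+1}b_{i+1}b_{i+1}^\top$ and let $\delta_{i+1}\to0$, the $i$ corresponding eigenvectors change by $o(1)$. The new one is orthogonal to them, so it tends to $\pm r_{i+1}$. The kernel of the full sum is spanned by $s_{K-1}$. Choosing $\delta_1\gg\delta_2\gg\cdots$ proves admissibility.

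Let $f=(a'/(1-a),1,\dots,1)$, so that $|f|^2=K+2L-2\le K(1+2/L)$. By induction $s_i\cdot f=a'/(1-a)$, and so $r_i\cdot f=-1$. In the sum $r_i\cdot f$, call the term with index $i$ the {\it central term}. It equals $a$. The terms before it add up to $-1-a$, and the terms after it vanish. Let $U'$ and $f'$ be obtained by reversing the order of the coordinates. For them the total is again $-1$ and the central term is $a$, but now the terms before it vanish.

Let $N=K^{2L}$, and let $\mathbf U$ be the $N\times N$ tensor product of $2L$ factors, which are $U$ in the odd places and $U'$ in the even places. Its columns are indexed by $n=\sum_jn_jK^{j-1}$. By Lemma \ref{L.6.1}(a) it is admissible. Let $\mathbf f$ be the corresponding product of copies of $f$ and $f'$, so that $|\mathbf f|^2\le e^4N$.

Consider a row $i$ of $\mathbf U$ none of whose factors is a last row. The proportion of such rows is $(1-1/K)^{2L}\ge1/2$. Let $n(i)$ be the index whose digits are the positions of the central terms. Sorting the indices $n<n(i)$ by the highest place $j$ at which they differ from $n(i)$, we get
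\[
\sum_{n<n(i)}\mathbf U_{i,n}\mathbf f_n=\sum_{j\text{ odd}}a^{2L-j}(-1-a)(-1)^{j-1}\le-La^{2L}\le-\frac L{16} .
\]
Now approximate $\mathbf U$ by the matrix of a measure with $N$ atoms, and apply Lemma \ref{L.6.1}(b) to that measure. Take $c_{N+n}=\pm\mathbf f_n/(e^2\sqrt N)$, with the signs of the columns, and $c_k=0$ for $k<N$. Since $16e^2<200$, \eqref{6.1} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.5}]
We will choose integers $L_j\ge400$ and put $N_j=2L_j^{4L_j}$, $M_0=1$, and $M_j=M_{j-1}N_j$. If $L_j$ is large compared to $M_{j-1}$, then $\log M_j/\log\log M_j\le5L_j$. So we can arrange that $W(M_j)\le2^{-j}L_j^2$. Let $\nu^{(j)}$ and $c^{(j)}_k$ be given by Lemma \ref{L.6.2} with $L=L_j$, and put
\[
\mu_1=\nu^{(1)},\qquad\mu_j=\mu_{j-1}\star_{\delta_j}\nu^{(j)} .
\]
The atoms of $\mu_j$ are labeled by tuples $(\xi_1,\dots,\xi_j)$, with $\xi_i$ an atom of $\nu^{(i)}$.

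Let $\delta_j\to0$ fast enough. Then the positions of the atoms converge to a continuous injective function $x(\xi)$ of the infinite sequence $\xi$, and its range has Lebesgue measure zero. The $\mu_j$ converge to the image $\mu$ of $\prod_j\nu^{(j)}$ under this map, which is singular continuous. Orthonormal polynomials depend continuously on the moments, so by Lemma \ref{L.6.1}(a) we can also ensure that
\begin{equation} \label{6.2}
\big|p_{M_{j-1}k}(x(\xi);\mu)-p_k(\xi_j;\nu^{(j)})\big|\le1/N_j\qquad\text{for all }j,\ \xi,\text{ and }k<N_j .
\end{equation}

Put $c_{M_{j-1}k}=jL_j^{-1}c_k^{(j)}$ for $1\le k<N_j$, and let all other $c_n$ be zero. Then $\sum c_n^2W(n)\le\sum j^22^{-j}<\infty$. If $\xi_j$ satisfies \eqref{6.1}, then \eqref{6.2} gives
\[
\max_{n<M_j}\Big|\sum_{M_{j-1}\le k\le n}c_kp_k(x(\xi);\mu)\Big|\ge\frac j{400} .
\]
These conditions on the $\xi_j$ are independent, and each has probability at least $1/2$. By the Borel--Cantelli lemma, infinitely many of them hold for $\mu$-almost every $x$.
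\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
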